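\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{oss}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\area}{area}

\begin{document}

\title[Stable hypersurfaces for elliptic integrands]{Stable hypersurfaces for elliptic integrands: regularity, compactness and min-max}
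\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every smooth elliptic integrand and every $n\geq 2$, we prove a compactness theorem for $n$-dimensional hypersurfaces that have constant anisotropic mean curvature, do not cross themselves and are stable for volume preserving deformations. Only the area and the mean curvature are assumed to be uniformly bounded. The limit and the convergence are smooth away from a closed set of zero $(n-2)$-dimensional measure. No bound on area ratios at small scales is needed; general integrands have no monotonicity formula to supply one. We deduce that every varifold which is almost minimizing, in the sense of Pitts, for an even elliptic integrand is a smooth embedded hypersurface with integer multiplicities, away from a singular set of the same size. This gives the regularity half of the Almgren--Pitts theory for all such integrands, in all dimensions and for sweepouts with any number of parameters.
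\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article is concerned with hypersurfaces $M^n\subset\R^{n+1}$ that are stable critical points, possibly subject to a constraint on the enclosed volume, of a functional
$$\FF(M)=\int_M F(x,\nu),$$
where $\nu$ is the unit normal and $F$ is a smooth elliptic integrand. In local coordinates such functionals include Riemannian area and the anisotropic surface energies.

For the area functional the theory is highly developed. Schoen--Simon \cite{SS} proved regularity and compactness for stable minimal hypersurfaces with small singular set. Wickramasekera \cite{Wic} replaced the smallness by a structural condition, and Bellettini--Wickramasekera \cite{BW} extended both results to constant mean curvature (CMC) and to stability for volume preserving deformations. The compactness theorem of \cite{SS} is also what makes the min-max construction of Almgren and Pitts \cite{Pitts} work in every dimension. All of this rests on the monotonicity formula, which turns a bound on the area into a bound on the area ratios $r^{-n}\area(M\cap B_r(x))$ at all points and all scales.

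By a theorem of Allard \cite{All74}, essentially only the area integrand has such a formula. Minimizers of $\FF$ have bounded area ratios by comparison, and Schoen--Simon--Almgren \cite{SSA} showed that their singular sets are $\Hc^{n-2}$-null. For stable hypersurfaces no comparison is available. Allard \cite{All83} proved an estimate of Schoen--Simon type for general integrands, but the compactness theory derived from it assumes uniform bounds on the area ratios. The lack of such bounds has been the central obstacle in anisotropic min-max theory; see \cite{DD}, \cite{DDL}. We show here that they are not needed.

\subsection{Stable hypersurfaces of constant anisotropic mean curvature}

As in \cite{BW}, a compactness theorem has to allow two sheets with opposite orientations to touch. We call a hypersurface \emph{quasi-embedded} if it has no other self-intersections. The following is a special case of Theorem~\ref{thm:compactness}.

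\medskip
\noindent\emph{{\bf Theorem.} Let $n\ge2$ and let $F$ be any smooth elliptic integrand on an open set $\Uc\subset\R^{n+1}$. Let $M_j$ be smooth, proper, quasi-embedded hypersurfaces of $\Uc$ with constant $F$-mean curvature $\lambda_j$, stable for volume preserving deformations. If the $\lambda_j$ are bounded and the areas are locally bounded, then a subsequence converges smoothly, with integer multiplicities, away from a closed set $\Sigma$ with $\Hc^{n-2}(\Sigma)=0$. The limit is quasi-embedded, has constant $F$-mean curvature and is stable for volume preserving deformations.}
\medskip

The full statement allows the $M_j$ to be singular, and gives a class of hypersurfaces that is closed under limits. The integrand need not be even, nor close to area.

\subsection{Minimal hypersurface theory: the Almgren--Pitts construction}

The Almgren--Pitts theory has two halves. The first is combinatorial. From a homotopy class of sweepouts, with any number of parameters, it produces a varifold that realizes the width and is \emph{almost minimizing} near all but finitely many points. The second half shows that almost minimizing varifolds are regular, and it is here that monotonicity is used.

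For elliptic integrands, De Philippis--De Rosa \cite{DD} treated surfaces in $3$-manifolds. De Philippis--De Rosa--Li \cite{DDL} proved the existence of a min-max hypersurface in every dimension, the critical step being an upper bound on the area ratios of the particular varifold that they construct. In their work on the anisotropic Weyl law, De Rosa--Halavati obtain regularity of min-max varifolds under restrictions on the dimension and for integrands close to area \cite[Corollary 9.6]{DH}. We prove the second half of the theory without any such restriction.

\medskip
\noindent\emph{{\bf Theorem} (Theorem~\ref{thm:minmax}). Let $n\ge2$ and let $F$ be any smooth even elliptic integrand. Every almost minimizing varifold for $F$ is an integral varifold whose support is a smooth embedded $F$-minimal hypersurface away from a closed set of zero $\Hc^{n-2}$-measure.}

\subsection{The difficulties caused by the absence of monotonicity}

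Stability bounds $\int|A|^2$ in terms of the area, where $A$ is the second fundamental form. So the natural exceptional set is the set where $r^{2-n}\int_{B_r}|A|^2$ stays large. Area ratios enter the classical argument in three places.

\emph{First,} they are needed to pass from small curvature to closeness to a hyperplane. We show that if $\int_{B_1}|A|^2$ is small, then in a smaller ball the normal is close to one line outside a set of small area, however many sheets there are (Theorem~\ref{thm:align}). The proof uses no equation, only the fact that plane sections of $M$ cannot cross. A De Giorgi iteration then removes the small set. This last step follows the method introduced for area by Bellettini \cite{Bel}, and is a version of the estimates of \cite{SS} and \cite{All83}. Stability allows us to use the ordinary Michael--Simon inequality in it, so the recent anisotropic inequality of \cite{FT} is not required.

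\emph{Second,} they are needed to cut off the singular set of a limit, since a set of finite $\Hc^{n-2}$-measure can have positive capacity with respect to a measure with unbounded area ratios. We show that this does not happen on a hypersurface with square integrable mean curvature (Theorem~\ref{thm:cap}). The use of potentials for this purpose goes back to Harvey--Lawson \cite{HL}.

\emph{Third,} in min-max theory they produce the tangent cones by which successive replacements are glued. We use no tangent cones. Instead we take replacements in thin lenses, and prove a unique continuation theorem for almost minimizing varifolds (Proposition~\ref{prop:uc}). Regularity follows from it by a short argument.

One part of the isotropic theory is \emph{not} recovered. We assume a priori, as in \cite{SS}, that the singular set has locally finite $\Hc^{n-2}$-measure. Whether the structural hypotheses of \cite{Wic} and \cite{BW} suffice for general integrands is left open.

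\section{Main theorems}

\subsection{Definitions, hypotheses and statements}\label{sec:defs}

Throughout, $n\ge2$, $\Uc\subset\R^{n+1}$ is open, and $B_r=B_r(0)$ is an open ball. For unit vectors $a,b$ we write $|a\wedge b|=(1-(a\cdot b)^2)^{1/2}$.

\begin{df}[\emph{Elliptic integrand}]
An elliptic integrand on $\Uc$ is a smooth positive function $F(x,p)$ on $\Uc\times(\R^{n+1}\setminus\{0\})$, positively $1$-homogeneous in $p$, such that $D_p^2F(x,\nu)$ is positive definite on $\nu^\perp$ for each $\nu\in S^n$. It is \emph{even} if $F(x,-p)=F(x,p)$. It is \emph{bounded by $\Lambda$} on $\Oc$ if, on $\Oc\times S^n$, we have $F\ge\Lambda^{-1}$, $D^2_pF\ge\Lambda^{-1}$ on $\nu^\perp$, and $F$ and its derivatives of order at most $4$ are bounded by $\Lambda$.
\end{df}

If $F$ is bounded by $\Lambda$ on $B_r(x_0)$ and $r\le1$, then $F(x_0+rx,p)$ is bounded by $\Lambda$ on $B_1$. Elliptic integrands, and evenness, are preserved by changes of coordinates. Any smooth volume form is the Lebesgue measure in suitable local coordinates. So our local results apply in manifolds.

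\begin{df}[\emph{Quasi-embedded hypersurface; singular set}]
A hypersurface of $\Uc$ consists of a relatively closed set $S\subset\Uc$ and a proper smooth immersion $\iota:M^n\to\Uc\setminus S$ with a continuous unit normal $\nu$. It is \emph{quasi-embedded} if $\nu(p)=-\nu(p')$ whenever $p\ne p'$ and $\iota(p)=\iota(p')$. A point of $\Uc$ is \emph{non-singular} if it has a neighbourhood $\Oc$ in which $M$ is the part lying over $\Oc\setminus S$ of a quasi-embedded hypersurface of $\Oc$ with empty exceptional set. The remaining points form the closed set $\sing M\subset S$.
\end{df}

We write $M\cap\Oc$ for $\iota^{-1}(\Oc)$, $|M|$ for the associated varifold, $\nabla$ for the gradient on $M$, $A=d\nu$ and $H=\tr A$. Integrals over $M$ are taken with respect to the induced area measure. With $\Psi=D^2_pF(x,\nu)$, the \emph{$F$-mean curvature} is
$$H_F=\tr(\Psi A)+\textstyle\sum_iF_{x_ip_i}(x,\nu).$$
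The first variation of $\FF$ along a vector field $X$ is the integral of
$$\mathcal B(X)=F\dv X-\nu\cdot(DX\,D_pF)+X\cdot D_xF .$$
On a compact smooth hypersurface $N$ with outer conormal $\eta$,
\begin{equation}\label{eq:first}
\int_N\mathcal B(X)=\int_NH_F\,X\cdot\nu+\int_{\partial N}X\cdot\big(F\eta-(D_pF\cdot\eta)\nu\big).
\end{equation}
So $M$ is critical for $\FF-\lambda\,\mathrm{vol}$ exactly when $H_F=\lambda$. In that case the second variation for normal speed $f$ is
$$Q(f)=\int_M\Psi(\nabla f,\nabla f)-qf^2,\qquad q=\tr(\Psi A^2)-R\cdot\nu,$$
where $R$ has components $R_l=\tr(\Psi_{x_l}A)+\sum_iF_{x_lx_ip_i}$. The Jacobi operator $Lf=\dv_M(\Psi\nabla f)+qf$ then satisfies
\begin{equation}\label{eq:jacobi}
L\nu=-R;
\end{equation}
see Appendix~\ref{app:var}. If $F$ is bounded by $\Lambda$ and $|\lambda|\le\Lambda$, then, with positive constants depending only on $n$ and $\Lambda$,
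\begin{equation}\label{eq:bounds}
|\tr(\Psi A)|\le C,\qquad|R|\le C(1+|A|),\qquad c|A|^2-C\le q\le C(1+|A|^2).
\end{equation}

We consider the following hypotheses on a quasi-embedded hypersurface $M$ of $\Uc$.
\begin{description}
\item[(I)] For each compact $K\subset\Uc$, both $\Hc^{n-2}(S\cap K)$ and $\int_{M\cap K}(1+H^2)$ are finite.
\item[(II)] $H_F=\lambda$ on $M$, for some constant $\lambda$.
\item[(III)] $M$ is \emph{weakly stable}: $Q(f)\ge0$ for every Lipschitz $f$ with compact support in $M$ and $\int_Mf=0$.
\end{description}
We call $M$ \emph{stable} if (III) holds without the condition $\int_Mf=0$.

\begin{oss}[\emph{on hypothesis} (I)]
Hypothesis (I) is only qualitative. It holds trivially when $S=\emptyset$. For the area integrand $H=\lambda$, so (I) reduces to local finiteness of the area and of $\Hc^{n-2}(S)$.
\end{oss}

\begin{thm}[\textbf{regularity}]\label{thm:regularity}
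Let $F$ be an elliptic integrand on $\Uc$ and let $M$ be a quasi-embedded hypersurface satisfying {\rm(I)--(III)}. Then $\int_{M\cap K}|A|^2<\infty$ for each compact $K\subset\Uc$, and $\Hc^{n-2}(\sing M)=0$. In particular $\sing M=\emptyset$ if $n=2$.
\end{thm}

We say that $M_j\to M$ \emph{smoothly with multiplicity $\theta$} in an open set if each of its points has a neighbourhood with the following property. For large $j$, $M_j$ is non-singular there and is a union of graphs, which converge smoothly, together with their normals, to the sheets of $M$; and exactly $\theta(p)\ge1$ of them converge to the sheet through $p\in M$.

\begin{thm}[\textbf{compactness}]\label{thm:compactness}
Let $F_j$, $F$ be elliptic integrands on $\Uc$ with $F_j\to F$ locally smoothly. Let $M_j$ be quasi-embedded hypersurfaces satisfying {\rm(I)--(III)} for $F_j$ and $\lambda_j$. Suppose that
$$\sup_j\big(|\lambda_j|+\area(M_j\cap K)\big)<\infty\qquad\text{for each compact }K\subset\Uc.$$
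Then, along a subsequence, $\lambda_j\to\lambda$ and there is a quasi-embedded hypersurface $M$, possibly empty, such that:
\begin{enumerate}
\item[(i)] $M$ satisfies {\rm(I)--(III)} for $F$ and $\lambda$, with $S=\sing M$ and $\Hc^{n-2}(S)=0$;
\item[(ii)] $M_j\to M$ smoothly with a locally constant multiplicity $\theta$ in $\Uc\setminus\sing M$, and $|M_j|\to\theta|M|$ as varifolds in $\Uc$.
\end{enumerate}
If the $M_j$ are stable, so is $M$.
\end{thm}

Both theorems rest on the following estimate, in which the area of $M$ plays no role.

\begin{thm}[\textbf{curvature estimate without area bounds}]\label{thm:eps}
Let $F$ be bounded by $\Lambda$ on $B_1$. Let $M$ be a quasi-embedded hypersurface of $B_1$ satisfying {\rm(I)} and {\rm(II)} with $|\lambda|\le\Lambda$, and suppose that
\begin{equation}\label{eq:almoststable}
Q(f)\ge-\Lambda\int_Mf^2\qquad\text{for all Lipschitz $f$ with compact support in $M$.}
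\end{equation}
There are $\e,C>0$ depending only on $n$ and $\Lambda$ such that, if $\int_M|A|^2\le\e$, then $\sing M\cap B_{1/2}=\emptyset$ and $|A|\le C$ on $M\cap B_{1/2}$.
\end{thm}

\subsection{Examples concerning the hypotheses and the conclusions}

\begin{oss}
Singularities occur for $n=3$: the cone over the Clifford torus minimizes an elliptic functional \cite{Mor}. So the codimension $7$ conclusion of \cite{SS}, \cite{Wic} and \cite{BW} is false for general integrands. Our conclusion is the one proved in \cite{SSA} for minimizers.
\end{oss}

\begin{oss}
Quasi-embeddedness cannot be dropped from Theorem~\ref{thm:regularity}, since a small neighbourhood of a branch point of a minimal surface in $\R^3$ is stable. Nor can the restriction on $S$ simply be dropped, as three half-hyperplanes with a common boundary show. For $n\ge3$, catenoids with small necks show that Theorem~\ref{thm:eps} fails without \eqref{eq:almoststable}.
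\end{oss}

\subsection{Consequences for min-max varifolds}\label{sec:minmaxdefs}

In this subsection $F$ is even. A varifold $V$ is a Radon measure on $\Uc\times(S^n/\pm)$; it is not assumed to be rectifiable. It is \emph{stationary} if $\int\mathcal B(X)\,dV=0$ for all $X\in C^1_c(\Uc;\R^{n+1})$. For a Caccioppoli set $\Omega$ we put $\FF(\Omega)=\int_{\partial^*\Omega\cap\Uc}F(x,\nu)\,d\Hc^n$. The next definition is the local form of that of Pitts \cite[3.1]{Pitts}.

\begin{df}[\emph{Almost minimizing varifold}]\label{df:am}
Suppose $\FF(\Omega)<\infty$. A \emph{$\delta$-chain} from $\Omega$ is a finite sequence of Caccioppoli sets $\Omega=\Omega_0,\Omega_1,\dots,\Omega_m$ with
$$\Omega_i\triangle\Omega\subset\subset\Uc,\qquad|\Omega_i\triangle\Omega_{i-1}|\le\delta,\qquad\FF(\Omega_i)\le\FF(\Omega)+\delta\qquad(1\le i\le m).$$
The set $\Omega$ is \emph{$(\e,\delta)$-minimizing} if $\FF(\Omega_m)\ge\FF(\Omega)-\e$ for every such chain. A varifold is \emph{almost minimizing} in $\Uc$ if it is the limit in $\Uc$ of varifolds $|\partial^*\Omega^j|$, where $\Omega^j$ is $(\e_j,\delta_j)$-minimizing, $\delta_j>0$ and $\e_j\to0$.
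\end{df}

This property passes to open subsets and is locally invariant under changes of coordinates.

We call $V$ \emph{regular} in an open set if it equals $\theta|M|$ there, where $M$ is a stable quasi-embedded hypersurface satisfying (I), $H_F=0$, and $\theta$ is a locally constant positive integer on $M$. Since $F$ is even, two touching sheets of such an $M$ solve the same equation as graphs. They never meet transversely, so by the Hopf lemma they coincide locally. By Theorem~\ref{thm:regularity}, the support of a regular varifold is therefore a smooth \emph{embedded} hypersurface away from a closed $\Hc^{n-2}$-null set.

\begin{thm}[\textbf{regularity of almost minimizing varifolds}]\label{thm:minmax}
Let $F$ be an even elliptic integrand and let $V$ be almost minimizing in $\Uc$. Then $V$ is regular in a neighbourhood of each point of $\Uc$.
\end{thm}

\begin{cor}\label{cor:minmax}
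Let $F$ be an even elliptic integrand on a closed manifold of dimension $n+1$, and let $V$ be a varifold that is almost minimizing near each point outside a finite set $P$. Then, away from $P$ and a closed $\Hc^{n-2}$-null subset of its complement, $V$ is a smooth embedded $F$-minimal hypersurface with locally constant integer multiplicity. The whole exceptional set is $\Hc^{n-2}$-null if $n\ge3$, and is contained in $P$ if $n=2$.
\end{cor}

\begin{oss}
The corollary is immediate from the theorem. Its hypothesis is the conclusion of the combinatorial half of min-max theory, which we do not reprove: see \cite[4.10]{Pitts} for area, and \cite[Section 9]{DH} for elliptic integrands. Indeed, a mod $2$ cycle is a boundary in each coordinate ball. Also, by compactness of the manifold, a varifold that is almost minimizing in all small annuli about each point is almost minimizing near all but finitely many points.
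\end{oss}

\section{Main steps of the proof: Capacity, Alignment and Sheeting Theorems}

The following three theorems are proved in Sections~\ref{sec:cap}--\ref{sec:sheet}. The first two involve neither $F$ nor stability.

\begin{thm}[Capacity Theorem]\label{thm:cap}
Let $M$ be a hypersurface of $\Uc$ satisfying {\rm(I)} and let $\phi\in C^1_c(\Uc)$. There are locally Lipschitz functions $\chi_j:M\to[0,1]$ such that $\phi\chi_j$ has compact support in $M$, $\chi_j\to1$ pointwise and $\int_M\phi^2|\nabla\chi_j|^2\to0$.
\end{thm}

\begin{oss}\label{oss:cap}
It follows that $\phi\chi_j\to\phi$ in $W^{1,2}(M)$. Taking $\phi=1$ on the support of a field $X\in C^1_c(\Uc;\R^{n+1})$, we also get $\int_M|X||\nabla\chi_j|\to0$. Hence Stokes' theorem and \eqref{eq:first}, for $F$ and for area, hold for compactly supported data in $\Uc$ with no contribution from $S$. The same is true for any union of components of $M$.
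\end{oss}

\begin{thm}[Alignment Theorem]\label{thm:align}
Let $k\in(0,1)$. There are $\e_0,C>0$ depending only on $n$ and $k$ with the following property. Let $M$ be a quasi-embedded hypersurface of $B_1$ with $\Hc^{n-1}(S)=0$ and $\Ec:=\int_M|A|^2\le\e_0$. Then for some $e\in S^n$,
$$\area\big(\{|\nu\wedge e|>k\}\cap B_{k/200}\big)\le C\,\Ec .$$
\end{thm}

\begin{thm}[Sheeting Theorem]\label{thm:sheet}
Let $F$ be bounded by $\Lambda$ on $B_1$, and let $M$ be a quasi-embedded hypersurface of $B_1$ satisfying {\rm(I)}, {\rm(II)} and \eqref{eq:almoststable}, with $|\lambda|\le\Lambda$. There are $k\in(0,\frac1{20}]$ and $\e_1,C>0$, depending only on $n$ and $\Lambda$, such that the following holds. If
$$\area\{|\nu\wedge e|>k\}\le\e_1\qquad\text{for some }e\in S^n,$$
then $\sing M\cap B_{1/8}=\emptyset$ and $|A|\le C$ in $B_{1/8}$. Moreover $M$ agrees in $B_{1/8}$ with a finite union of smooth graphs over $e^\perp\cap B_{1/4}$, which have gradient at most $\frac14$ and lie in the closure of $\iota(M)$.
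\end{thm}

\begin{oss}\label{oss:lower}
If $M$ satisfies the hypotheses in the first sentence of Theorem~\ref{thm:sheet} and meets $B_{1/8}$, then $\area(M)\ge c(n,\Lambda)>0$. Indeed, either $\area(M)>\e_1$ or $M$ contains one of the graphs.
\end{oss}

\begin{proof}[Proof of Theorem~\ref{thm:eps}]
Let $x\in B_{1/2}$ and let $k$ be as in Theorem~\ref{thm:sheet}. For small $\e$, Theorem~\ref{thm:align} applies in $B_{1/2}(x)$ after rescaling. It gives $e$ with $\area(\{|\nu\wedge e|>k\}\cap B_{k/400}(x))\le C\e$. For small $\e$, Theorem~\ref{thm:sheet} then applies in $B_{k/400}(x)$ after rescaling.
\end{proof}

\section{Proof of the Capacity Theorem}\label{sec:cap}

Suppose first that $n\ge3$. Let $K=S\cap\spt\phi$, which we may assume to be non-empty.

\emph{Step 1: there is a finite measure $\omega$ on $K$ whose potential
$$u(x)=\int|x-y|^{2-n}\,d\omega(y)$$
is infinite at every point of $K$.} Let $\omega_0$ be the restriction of $\Hc^{n-2}$ to $K$. It has positive upper $(n-2)$-density at all points of $K$ outside an $\Hc^{n-2}$-null set $K_0$ \cite[\S3]{Sim}. At such points its potential is infinite, because a finite potential at $x$ would give
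$$r^{2-n}\omega_0(B_r(x))\le\int_{B_r(x)}|x-y|^{2-n}d\omega_0(y)\to0.$$
For each $m\ge1$ cover $K_0$ by balls $B_{r_{m,i}}(y_{m,i})$ centred in $K_0$, with $\sum_ir_{m,i}^{n-2}\le2^{-m}$. The measure $\omega_m=\sum_ir_{m,i}^{n-2}\delta_{y_{m,i}}$ has potential at least $1$ on $K_0$. Take $\omega=\sum_{m\ge0}\omega_m$.

\emph{Step 2: $\log u$ has finite energy.} On any hypersurface,
$$\Delta_M|x|^{2-n}=-(n-2)|x|^{-n-2}\big(n(x\cdot\nu)^2-H|x|^2\,x\cdot\nu\big)\le\tfrac14H^2|x|^{2-n},$$
by completing the square. The function $u$ is smooth and positive off $K$, and so $\Delta_Mu\le\frac14H^2u$. Thus $v=\log u$ satisfies
\begin{equation}\label{eq:logu}
\Delta_Mv+|\nabla v|^2\le\tfrac14H^2\qquad\text{on }M.
\end{equation}
Let $\zeta_j(t)=\min\{1,(j+1-t)_+\}$ and $\chi_j=\zeta_j(v)$. Since $u$ is lower semicontinuous, $\{v\le j+1\}\cap\spt\phi$ is a compact subset of $\Uc\setminus S$. Hence $\phi\chi_j$ has compact support in $M$. Multiply \eqref{eq:logu} by $\phi^2\chi_j$ and integrate by parts. As $\zeta_j'\le0$,
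$$\int\phi^2\chi_j|\nabla v|^2\le\tfrac14\int\phi^2H^2+2\int\phi\chi_j\nabla\phi\cdot\nabla v .$$
By Young's inequality and monotone convergence,
$$\int\phi^2|\nabla v|^2\le\int\big(\tfrac12\phi^2H^2+4|\nabla\phi|^2\big)<\infty .$$
Therefore $\int\phi^2|\nabla\chi_j|^2=\int_{\{j<v<j+1\}}\phi^2|\nabla v|^2\to0$.

If $n=2$, apply this to $M\times\R$, $S\times\R$ and $\phi(x)\phi_0(t)$, where $\phi_0\in C^1_c(\R)$ equals $1$ on $[0,1]$. By Fubini's theorem a subsequence of $\chi_j(\cdot,t)$ has the required properties for almost every $t\in[0,1]$.\qed

\section{Proof of the Alignment Theorem}

Let $\delta=k/100$. For $a\in S^n$ and $\sigma>0$ put $M_{a,\sigma}=\{p\in M:|\nu(p)-a|<\sigma\}$, and let $\pi_a$ be the orthogonal projection onto $a^\perp$.

On $M_{a,3\delta}$ the map $\pi_a$ is a local diffeomorphism with Jacobian $\nu\cdot a\in(\frac12,1]$, and $M_{a,3\delta}$ is locally a graph of slope at most $4\delta$. For $v\in a^\perp\setminus\{0\}$ let $Y_v$ be the vector field on $M_{a,3\delta}$ with $d\pi_a(Y_v)=v$. Its local flow has three properties.
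\begin{itemize}
\item It preserves the measure $(\nu\cdot a)\,d\mathrm{area}$.
\item Along a trajectory, the speed is at most $2|v|$ and $|\dot\nu|\le2|v||A|$.
\item Each trajectory lies in a $2$-plane parallel to $a$ and $v$. If this plane misses $S$, then by properness the trajectory continues for as long as it stays in a compact part of $B_1$ and $|\nu-a|$ stays bounded away from $3\delta$.
\end{itemize}
Since $\Hc^{n-1}(S)=0$, almost every plane in any family of parallel $2$-planes misses $S$.

Call $a$ \emph{heavy} if $\area(M_{a,\delta}\cap B_{\delta/2})>C_1\Ec$, where $C_1=C_1(n)$ is a large constant fixed below.

\emph{Step 1: a heavy direction covers most of a disk.} Let $a$ be heavy and let
$$Z=(a^\perp\cap B_{\delta/2})\setminus\pi_a(M_{a,2\delta}\cap B_{3\delta}).$$
For $0<|v|<\delta$ let $E_v$ be the set of $p\in M_{a,\delta}\cap B_{\delta/2}$ whose $Y_v$-trajectory leaves $M_{a,2\delta}$ at some first time $T(p)\le1$. For such $p$ we have $\delta\le2\delta\int_0^{T(p)}|A|\,dt$, hence $\int_0^{T(p)}|A|^2dt\ge\frac14$. Integrate this over $E_v$. At each time the flow is injective and measure preserving, so $\area(E_v)\le8\Ec$.

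A trajectory starting in $B_{\delta/2}$ stays in $B_{3\delta}$ up to time $1$. So, for each $v$, almost every $p\in M_{a,\delta}\cap B_{\delta/2}$ with $\pi_a(p)+v\in Z$ belongs to $E_v$. Integrating over $v$,
$$\area(M_{a,\delta}\cap B_{\delta/2})\,\Hc^n(Z)\le8\omega_n\delta^n\Ec ,$$
where $\omega_n$ is the volume of the unit $n$-ball. As $a$ is heavy,
\begin{equation}\label{eq:Z}
\Hc^n(Z)\le8\omega_n\delta^n/C_1.
\end{equation}

\emph{Step 2: any two heavy directions satisfy $|a\wedge b|\le k/2$.} Suppose not. Let $P$ be the span of $a$ and $b$, and consider the planes $P_\xi=\xi+P$ for $\xi\in\Xi:=P^\perp\cap B_{\delta/4}$. Let $v_a$ be a unit vector in $P\cap a^\perp$.

If $P_\xi$ misses $M_{a,2\delta}\cap B_{3\delta}$, then $Z$ contains the segment $\{\xi+sv_a:|s|<\delta/4\}$. By \eqref{eq:Z}, for large $C_1$ this happens for less than one eighth of $\Xi$.

Next, parametrize the curves making up $M_{a,3\delta}\cap P_\xi$ by $t=x\cdot v_a$. By the area formula and Fubini's theorem,
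$$\int_\Xi\Big(\int_{M_{a,3\delta}\cap P_\xi}|A|^2dt\Big)d\xi\le\Ec.$$
For small $\e_0$, the inner integral is therefore less than $\delta^2$ outside one eighth of $\Xi$.

The same statements hold for $b$. Fix $\xi\in\Xi$ outside these four exceptional sets and with $P_\xi\cap S=\emptyset$. Follow $Y_{v_a}$ from a point of $M_{a,2\delta}\cap B_{3\delta}\cap P_\xi$ for times $|t|\le\frac14$. By the Cauchy--Schwarz inequality $\nu$ changes by less than $\delta$ in either direction, so the trajectory exists. It is a curve $\gamma_a\subset P_\xi$ lying in the strip $\{|x\cdot a|\le4\delta\}$, along which $x\cdot v_a$ takes all values in $[-\frac15,\frac15]$.

Since $|v_a\cdot b|=|a\wedge b|>50\delta$, the points of $\gamma_a$ with $x\cdot v_a=\pm\frac15$ lie on opposite sides of the strip $\{|x\cdot b|\le4\delta\}$. In the same way we find a curve $\gamma_b$ which lies in the second strip and crosses the first. Each curve thus joins one pair of opposite sides of the parallelogram common to the strips, and so the curves meet.

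At a common point $M$ has two normals, within $3\delta$ of $a$ and of $b$ respectively. They are not parallel, which contradicts quasi-embeddedness.

\emph{Step 3: conclusion.} Cover $S^n$ by $N(n,k)$ caps $\{|\nu-a_i|<\delta\}$. Let $e$ be a heavy direction, or any direction if none is heavy. A point with $|\nu\wedge e|>k$ lies in some $M_{a_i,\delta}$ with $|a_i\wedge e|>k/2$, and this $a_i$ is not heavy. So such points in $B_{\delta/2}$ have area at most $N C_1\Ec$.\qed

\section{Proof of the Sheeting Theorem}\label{sec:sheet}

Constants in this section depend only on $n$ and $\Lambda$. Let $G(p)=|p-(p\cdot e)e|$ and $g=G(\nu)=|\nu\wedge e|$. Then $0\le g\le1$ and $|\nabla g|\le|A|$.

\subsection{An inequality of Schoen type}

The function $G$ is $1$-homogeneous. Where $g>0$ we have $D^2G(\nu)=\Pi/g$, where $\Pi$ is the orthogonal projection onto $\{e,\nu\}^\perp$. By Euler's identity and \eqref{eq:jacobi},
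$$Lg=g^{-1}\tr(\Pi A\Psi A)-DG(\nu)\cdot R\ \ge\ \Lambda^{-1}|A\Pi|^2-|R| .$$
Let $\tau$ be a unit tangent vector orthogonal to the range of $\Pi$. The quantity $|A\Pi|$ controls every entry of the symmetric form $A$ except $A(\tau,\tau)$. That entry is controlled by the others and a constant, because $|\tr(\Psi A)|\le C$ and $\Psi(\tau,\tau)\ge\Lambda^{-1}$. So $|A|^2\le C(1+|A\Pi|^2)$, and \eqref{eq:bounds} gives
$$Lg\ge2c_1|A|^2-C\qquad\text{on }\{g>0\}$$
for some $c_1>0$. Since $q\le C(1+|A|^2)$, we can fix $k\in(0,\frac1{20}]$ so small that, for all $\kappa\in[k,2k]$,
$$L(g-\kappa)=Lg-\kappa q\ge c_1|A|^2-C\qquad\text{on }\{g>0\}.$$

Let $w=(g-\kappa)_+$, and let $\phi$ be Lipschitz with compact support in $M$. Integration by parts gives
$$Q(w\phi)=\int w^2\Psi(\nabla\phi,\nabla\phi)-\int_{\{g>\kappa\}}\phi^2w\,L(g-\kappa).$$
By \eqref{eq:almoststable} and $w\le1$,
\begin{equation}\label{eq:schoen}
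\int w|A|^2\phi^2\le C\int_{\{g>\kappa\}}\big(\phi^2+|\nabla\phi|^2\big).
\end{equation}

\subsection{De Giorgi iteration}

Apply the Michael--Simon inequality \cite{MS},
$$\|f\|_{L^{n/(n-1)}(M)}\le C\int\big(|\nabla f|+|Hf|\big),$$
to $f=w^3\phi^2$. We have
$$|\nabla f|+|Hf|\le Cw|A|^2\phi^2+Cw^3(\phi^2+|\nabla\phi|^2),$$
so \eqref{eq:schoen} yields
$$\|w^3\phi^2\|_{L^{n/(n-1)}(M)}\le C\int_{\{g>\kappa\}}\big(\phi^2+|\nabla\phi|^2\big).$$
By Remark~\ref{oss:cap} and Fatou's lemma, this holds for all $\phi\in C^1_c(B_1)$.

Put $\kappa_m=2k-2^{-m}k$, $r_m=\frac12+2^{-m-1}$ and $a_m=\area(\{g>\kappa_m\}\cap B_{r_m})$. Take $\kappa=\kappa_m$ and a cut-off function $\phi$ between $B_{r_{m+1}}$ and $B_{r_m}$. Then
$$(2^{-m-1}k)^3\,a_{m+1}^{(n-1)/n}\le C4^ma_m .$$
This recursion is superlinear. Hence $a_m\to0$ provided $a_0\le\e_1$ with $\e_1$ small. Thus $g\le2k\le\frac1{10}$ on $M\cap B_{1/2}$.

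\subsection{Decomposition into graphs}

The sets $M^\pm=\{\pm\nu\cdot e>0\}\cap B_{1/2}$ are unions of components of $M\cap B_{1/2}$. Each is embedded, since $M$ is quasi-embedded.

By Remark~\ref{oss:cap}, the current defined by $M^+$ has no boundary in $B_{1/2}$. So there is an integer valued $h\in BV(B_{1/2})$ with $Dh=-\nu\,\Hc^n|_{M^+}$. By the coarea formula, $M^+$ is the sum of the boundaries of the sets $E_i=\{h\ge i\}$, whose outer normal is $\nu$ almost everywhere \cite[\S27]{Sim}.

As $g\le\frac1{10}$, each $\mathbf 1_{E_i}$ is non-increasing in every direction within $80^\circ$ of $e$. If $\partial E_i$ meets $B_{1/8}$, it follows that over $e^\perp\cap B_{1/4}$ it is the graph of a function $u_i$ with Lipschitz constant at most $\frac14$. There are finitely many such $i$, because $M\cap B_{1/2}$ has finite area.

Away from $S$ the graph of $u_i$ is an open part of $M^+$. So $u_i$ solves the equation $H_F=\lambda$ off a closed $\Hc^{n-1}$-null set. For graphs this equation has the form $\dv\mathbf a(y,u,Du)=b(y,u,Du)$, and here $\mathbf a$ and $b$ are bounded. An $\Hc^{n-1}$-null compact set can be cut off by functions whose gradients are small in $L^1$, so $u_i$ is a weak solution on the whole disk. By the De Giorgi--Nash and Schauder theories \cite{GT}, $u_i$ is smooth, with $|D^2u_i|\le C$ on $e^\perp\cap B_{1/8}$.

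The $u_i$ are ordered and no two agree on an open set. By the strong maximum principle their graphs are disjoint. The same reasoning applies to $M^-$. A graph from $M^+$ cannot meet a graph from $M^-$ transversely, since the intersection would be $(n-1)$-dimensional and so not contained in $S$. The union of all the graphs is therefore a quasi-embedded extension of $M$ to $B_{1/8}$.\qed

\section{Proof of the Regularity and Compactness Theorems}

We first reduce weak stability to \eqref{eq:almoststable}. As in \cite{BW}, the starting point is that $M$ is stable in at least one of any two disjoint regions.

\begin{lem}\label{lem:local}
There is $r_0=r_0(n,\Lambda)\in(0,1]$ with the following property. Let $r\le r_0$, and let $M$ be quasi-embedded and satisfy {\rm(I)--(III)} in $B_{4r}(x)$. Suppose that $F$ is bounded by $\Lambda$ there, $|\lambda|\le\Lambda$ and $\area(M\cap B_{4r}(x))\le\Lambda$. Then $Q(f)\ge-\Lambda'\int f^2$ for all Lipschitz $f$ with compact support in $M\cap B_r(x)$, where $\Lambda'=\Lambda'(n,\Lambda,r)$.
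\end{lem}

\begin{proof}
Take $x=0$, and suppose $Q(f)<0$, so that $\int f\ne0$. If $\psi$ is supported outside $\overline B_r$, then $\psi-tf$ has mean zero for some $t$. Hence $Q(\psi)\ge-t^2Q(f)\ge0$. So $M$ is stable in $B_{4r}\setminus\overline B_r$.

We claim that $M$ contains a point $y$ with $2r<|y|<3r$. Otherwise we may use in \eqref{eq:first} a field which equals the position vector near $\overline B_{2r}$ and is supported in $B_{3r}$. This gives
$$\int_{M\cap\overline B_{2r}}\big(nF+x\cdot D_xF-\lambda\,x\cdot\nu\big)=0 .$$
For small $r_0$ the integrand is positive, a contradiction.

By Remark~\ref{oss:lower}, $\area(M\cap B_{r/2}(y))\ge cr^n$. Using Theorem~\ref{thm:cap} and $q\ge-C$, we find $\psi$ with compact support in $M\cap B_r(y)$ such that $\int\psi\ge cr^n/2$ and $Q(\psi)\le Cr^{-2}$. With $t=\int f/\int\psi$, hypothesis (III) gives
$$Q(f)\ge-t^2Q(\psi)\ge-Cr^{-2n-2}\Lambda\int f^2. \qedhere$$
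\end{proof}

By \eqref{eq:bounds} and Remark~\ref{oss:cap}, the lemma implies
\begin{equation}\label{eq:totalcurv}
\int_{M\cap B_{r/2}(x)}|A|^2\le C(n,\Lambda,r).
\end{equation}
It also implies that \eqref{eq:almoststable} holds after rescaling any ball $B_s(y)\subset B_r(x)$ with $s^2\Lambda'\le\Lambda$ to unit size.

\begin{proof}[Proof of Theorem~\ref{thm:regularity}]
The first assertion follows from \eqref{eq:totalcurv}. Let $K\subset\sing M$ be compact. By Theorem~\ref{thm:eps} there is $\e>0$ such that $\int_{M\cap B_s(x)}|A|^2\ge\e s^{n-2}$ for all $x\in K$ and all small $s$. The Vitali covering lemma gives
$$\Hc^{n-2}(K)\le C\e^{-1}\int_{M\cap\Oc}|A|^2$$
for every open $\Oc\supset K$. The right side tends to $0$ as $\Oc$ shrinks to $K$, because $\iota(M)\cap K=\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compactness}]
\emph{Step 1: the exceptional set.} Lemma~\ref{lem:local} and \eqref{eq:totalcurv} hold locally uniformly in $j$. By Remark~\ref{oss:cap}, the first variation of area of $|M_j|$ is represented by the mean curvature of $M_j$, which is locally bounded in $L^1$. We pass to a subsequence along which $\lambda_j\to\lambda$, the measures $|A_j|^2\,d\mathrm{area}$ converge to a Radon measure $\mu$ on $\Uc$, and $|M_j|$ converges to a varifold $V$. By Allard's compactness theorem \cite{All72}, $V$ is integral.

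Let $\Uc\setminus\Sigma$ be the open set of points near which, for all large $j$, $M_j$ is non-singular with uniformly bounded curvature. By Theorem~\ref{thm:eps}, each $x\in\Sigma$ satisfies $\mu(\overline B_s(x))\ge\e s^{n-2}$ for all small $s$, with $\e>0$ locally uniform. So $\Sigma$ has locally finite $\Hc^{n-2}$-measure. In particular $\|V\|(\Sigma)=0$.

\emph{Step 2: the limit.} Locally in $\Uc\setminus\Sigma$, $M_j$ is a union of boundedly many graphs with uniform estimates of all orders. After a diagonal argument these converge smoothly. Let $M\subset(\Uc\setminus\Sigma)\times S^n$ be the set of pairs (point, normal) on the limit graphs.

Limit graphs do not meet transversely, since the $M_j$ would then do so. Two limit graphs through one point with the same normal are limits of disjoint graphs. They are therefore ordered, and coincide locally by the strong maximum principle. So $M$ is a quasi-embedded hypersurface with exceptional set $\Sigma$. We have $M_j\to M$ smoothly with a locally constant multiplicity $\theta$ in $\Uc\setminus\Sigma$, and $V=\theta|M|$. Hypothesis (II) is clear for $M$, and (I) follows from \eqref{eq:totalcurv}.

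\emph{Step 3: $\Sigma=\sing M$.} Clearly $\sing M\subset\Sigma$. Let $x\notin\sing M$, and let $k$ be the constant of Theorem~\ref{thm:sheet} near $x$. There are $e\in S^n$ and a small $s>0$ with $|\nu\wedge e|<k/2$ on $M\cap B_{2s}(x)$. By varifold convergence,
$$\area\big(\{|\nu_j\wedge e|\ge k\}\cap\overline B_s(x)\big)\to0.$$
Theorem~\ref{thm:sheet} shows that $x\notin\Sigma$.

\emph{Step 4: stability.} Let $f$ be Lipschitz with compact support in $M$. Over a neighbourhood of $\spt f$, the sheets of $M_j$ that converge to $M$ with their normals are locally normal graphs. They have distinct heights, because they have the same orientation. The highest one is thus globally defined. It gives embeddings of this neighbourhood into $M_j$, converging smoothly to $\iota$.

Transplant $f$ to $M_j$ by these embeddings. If $\int_Mf=0$, correct the mean by an $o(1)$ multiple of a fixed test function. In the limit, weak stability (or stability) of the $M_j$ gives $Q(f)\ge0$.

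So $M$ satisfies (I)--(III), and $\Hc^{n-2}(\sing M)=0$ by Theorem~\ref{thm:regularity}.
\end{proof}

\section{Proof of Theorem~\ref{thm:minmax}}

From now on $F$ is even. For a varifold $W$, let $\reg W$ be the set of points of $\spt\|W\|$ near which $W$ is an integer multiple of a smooth embedded hypersurface. Suppose that $W$ is regular in an open set. Then, in that set, $\spt\|W\|\setminus\reg W$ is $\Hc^{n-2}$-null. Moreover, by Remark~\ref{oss:cap}, \emph{the restriction of $W$ to any union of components of $\reg W$ is regular and stationary} there.

\subsection{Replacements}

The following construction is that of Pitts \cite[3.11]{Pitts}. The new ingredient in it is Theorem~\ref{thm:compactness}.

\begin{lem}\label{lem:repl}
Let $V$ be almost minimizing in $\Uc$. Then $V$ is stationary. For each compact $K\subset\Uc$ there is a varifold $V^*$, called a \emph{replacement} of $V$ in $K$, such that:
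\begin{enumerate}
\item[(a)] $V^*$ is almost minimizing in $\Uc$, and $V^*=V$ in $\Uc\setminus K$;
\item[(b)] $\int_KF\,dV^*\le\int_KF\,dV$;
\item[(c)] $V^*$ is regular in the interior of $K$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Omega^j$ be as in Definition~\ref{df:am}. If $V$ were not stationary, the flow of some vector field would decrease $\FF(\Omega^j)$ monotonically, by an amount independent of $j$ for large $j$. Discretizing the flow would give a $\delta_j$-chain, contradicting $\e_j\to0$.

Minimize $\FF$ over the endpoints of those $\delta_j$-chains from $\Omega^j$ that change it only in $K$. A minimizing sequence has a subsequence converging in $L^1$ to a set $\Omega^j_*$. By lower semicontinuity, $\Omega^j_*$ can be appended to a chain far along the sequence. So it is a minimizer, and $\FF(\Omega^j_*)\le\FF(\Omega^j)$. By concatenating chains we see that $\Omega^j_*$ is $(\e_j,\delta_j)$-minimizing. Hence any subsequential limit $V^*$ of $|\partial^*\Omega^j_*|$ satisfies (a) and (b).

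Concatenation also shows that $\Omega^j_*$ minimizes $\FF$ among sets that differ from it by a subset of $K$ of volume at most $\delta_j$. By \cite{SSA}, in the interior of $K$ its boundary is smooth and embedded away from a closed $\Hc^{n-2}$-null set. The smooth part has $H_F=0$ and is stable.

Comparison with small balls bounds the area ratios of this boundary, with a constant that may depend on $j$. So the singular set can be cut off in the stability inequality by the usual covering argument. By \eqref{eq:bounds}, $|A|$ is locally in $L^2$, and (I) holds. Theorem~\ref{thm:compactness} now gives (c).
\end{proof}

\subsection{Unique continuation}

Nothing is assumed about the regularity of $W$ in the next statement, apart from its behaviour near one point.

\begin{prop}\label{prop:uc}
Let $W$ be almost minimizing in $\Uc$. Let $\Gamma\subset\Uc$ be a connected smooth embedded hypersurface with $H_F=0$, not necessarily closed in $\Uc$, and let $\theta$ be a positive integer. If $W=\theta|\Gamma|$ in a neighbourhood of one point of $\Gamma$, then $W=\theta|\Gamma|$ in a neighbourhood of every point of $\Gamma$.
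\end{prop}

\begin{proof}
Let $\Gamma_0\subset\Gamma$ be the open set of points near which $W=\theta|\Gamma|$. We must show that every point of $\Gamma\cap\overline{\Gamma_0}$ lies in $\Gamma_0$.

Take coordinates $(y,z)\in\R^n\times\R$ centred at such a point, in which $\Gamma=\{z=0\}$, and let $e=\partial_z$. Choose $y_0\in\Gamma_0\setminus\{0\}$ with $\rho=|y_0|$ small, and put $D=\{|y|<\rho,\ z=0\}$. Choose $r_1\in(0,\rho/10)$ such that $W=\theta|\Gamma|$ in $\Oc=B_{6r_1}(y_0)$. For small $\alpha>0$ let $W_\alpha$ be a replacement of $W$ in the lens
$$K_\alpha=\{|y|\le\rho,\ |z|\le\alpha\varphi(y)\},\qquad\varphi=\rho^2-|y|^2 .$$
The masses of the $W_\alpha$ are locally bounded, uniformly in $\alpha$.

Let $L$ be the Jacobi operator of $\Gamma$. For small $\rho$ we have $L\varphi\le-c<0$ on $\overline D$. With respect to the outer normal, both faces of $K_\alpha$ thus have $F$-mean curvature $-\alpha L\varphi+O(\alpha^2)>0$. By Lemma~\ref{lem:mp}(i), the support of $W_\alpha$ does not touch these faces in $\Oc\cap\{|y|<\rho\}$. Hence $W_\alpha$ is regular in $\Oc\cap\{|y|<\rho\}$.

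\emph{Step 1: area ratios along the edge of the lens.} For $y\in\partial D\cap B_{r_1}(y_0)$ and $r\le4r_1$, let
$$m_\alpha(y,r)=\|W_\alpha\|(B_r(y))/(\omega_nr^n).$$
Consider sequences $\alpha_j\to0$, $y_j\in\partial D\cap B_{r_1}(y_0)$, $s_j\le r_1$ and $c_j\ge1$, such that $m_{\alpha_j}(y_j,4s_j)/c_j$ is bounded and $c_j^{-1}$ converges. Rescale $c_j^{-1}W_{\alpha_j}$ from $B_{4s_j}(y_j)$ to $B_4$.

A subsequential limit is stationary for the limit of the rescaled integrands. It is supported in $\{z=0\}$, since $|z|\le C\alpha_js_j$ on $K_{\alpha_j}\cap B_{4s_j}(y_j)$. By Lemma~\ref{lem:const} it is a constant multiple of $\{z=0\}$. The constant can be read off outside $D$, where $W_{\alpha_j}=\theta|\Gamma|$. Thus
\begin{equation}\label{eq:blow}
\text{the rescaled varifolds converge to }\ \theta\,(\lim c_j^{-1})\,|\{z=0\}| .
\end{equation}

It follows that, for small $\alpha$, all $y$ as above and all $r\le r_1$,
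$$m_\alpha(y,r)\le2\theta+\tfrac12m_\alpha(y,4r).$$
For otherwise we could apply \eqref{eq:blow} with $c_j=m_{\alpha_j}(y_j,s_j)>2\theta$. The limit would have density at most $\frac12$, and yet mass $\omega_n$ in $B_1$.

Iterating the inequality from the scale $r_1$ downwards, we see that $m_\alpha$ is bounded independently of $\alpha$, $y$ and $r$. So \eqref{eq:blow} always holds with $c_j=1$, and $W_\alpha$ has no mass on $\partial D\cap B_{r_1}(y_0)$.

\emph{Step 2: for small $\alpha$, $W_\alpha=\theta|\Gamma|$ in $\Oc'=B_{r_1/4}(y_0)$.} Let $y'\in D\cap\Oc'$, let $d$ be its distance from $\partial D$, and let $y$ be the nearest point of $\partial D$. The varifold $W_\alpha$ is regular in $B_{d/2}(y')\subset B_{4d}(y)$. By \eqref{eq:blow}, for small $\alpha$ the Sheeting Theorem applies in this ball, uniformly in $y'$, and the sheets have total multiplicity $\theta$. Ordering the sheets, we find that over $D\cap\Oc'$,
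$$W_\alpha=\sum_{i=1}^\theta|\mathrm{graph}\,u_i|,\qquad|Du_i|\le\tfrac14,\qquad|u_i|\le\alpha\varphi,$$
where the $u_i$ are smooth solutions of $H_F=0$. They vanish on $\partial D\cap\Oc'$, and so by boundary regularity for quasilinear elliptic equations they are smooth up to it.

Let $\nu_i$ be the upward normal of the $i$th graph. Use in \eqref{eq:first} the field $X=\psi\,\mathbf n$, where $\mathbf n=(y/|y|,0)$ and $\psi\in C^1_c(\Oc')$. At a point of $\partial D$ write $Du_i=s\,\mathbf n$. Then
$$\nu_i=\frac{e-s\mathbf n}{\sqrt{1+s^2}},\qquad\eta=\frac{\mathbf n+se}{\sqrt{1+s^2}} .$$
Since $F=D_pF\cdot\nu_i$, the boundary integrand of the $i$th graph is
$$\psi\,\frac{D_pF\cdot(\nu_i+s\eta)}{\sqrt{1+s^2}}=\psi\,D_pF(x,\nu_i)\cdot e .$$
The part of $W_\alpha$ outside $D$ contributes $-\theta\psi F(x,e)$. As $W_\alpha$ is stationary,
$$\sum_{i=1}^\theta\big(F(x,e)-D_pF(x,\nu_i)\cdot e\big)=0\qquad\text{on }\partial D\cap\Oc'.$$
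By ellipticity each term is non-negative, and vanishes only if $\nu_i=e$. So each $u_i$ has the same Cauchy data as the solution $0$. By unique continuation \cite{Aro}, $u_i\equiv0$.

\emph{Step 3: the replacement splits along $D$.} The varifold $W_\alpha$ is regular near each point of $D$. Let $D'$ be $D$ minus the closed $\Hc^{n-2}$-null set $\spt\|W_\alpha\|\setminus\reg W_\alpha$. It is connected. The set of points of $D'$ near which $W_\alpha=\theta|D|$ is open, and it is non-empty by Step 2. By \cite{Aro} it is also closed in $D'$. So it is all of $D'$.

Let $W_\alpha^+$ be the restriction of $W_\alpha$ to $\{z>0\}$. In the interior of $K_\alpha$ it is the restriction of $W_\alpha$ to a union of components of $\reg W_\alpha$. So it is stationary near $D$, and hence in the whole cylinder $\mathcal C=\{|y|<\rho,\ |z|<\rho\}$.

\emph{Step 4: conclusion.} Let $W^+$ be a subsequential limit of $W^+_\alpha$ in $\mathcal C$ as $\alpha\to0$. It is stationary and supported in $\{z\ge0\}$. It equals $W$ on $\{z>0\}$, and it vanishes in $\Oc'\cap\mathcal C$ by Step 2.

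By Lemma~\ref{lem:mp}(ii), $\spt\|W^+\|\cap D$ is open and closed in $D$. It misses $\Oc'$, so it is empty. The same argument applies below $D$. Thus, in a neighbourhood of $D$, the varifold $W$ is supported in $D$. By Lemma~\ref{lem:const} it is a constant multiple of $|D|$ there. The constant is $\theta$, since $D$ meets $\Oc$. Hence $0\in\Gamma_0$.
\end{proof}

\subsection{Conclusion of the proof}

Take the given point to be the origin. Choose $r$ so small that $B_{4r}\subset\subset\Uc$ and the spheres $\partial B_s$, $s\le4r$, have positive $F$-mean curvature. Let $V_1$ be a replacement of $V$ in $\overline B_{3r}\setminus B_r$, and let $V_2$ be a replacement of $V_1$ in $\overline B_{2r}$. Both are almost minimizing in $\Uc$. Put
$$M_1=\reg V_1\cap(B_{3r}\setminus\overline B_r),\qquad M_2=\reg V_2\cap B_{2r}.$$

Each component $\Gamma$ of $M_1$ is stationary in $B_{3r}\setminus\overline B_r$. It is not contained in $\overline B_{2r}$, for otherwise Lemma~\ref{lem:mp}(i) would fail at a point of $\overline\Gamma$ farthest from the origin. Outside $\overline B_{2r}$ we have $V_2=V_1$. So Proposition~\ref{prop:uc}, applied to $V_2$ and $\Gamma$, shows that
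\begin{equation}\label{eq:agree}
V_2=V_1\quad\text{near every point of }M_1.
\end{equation}
In particular $M_1\cap B_{2r}\subset M_2$.

Let $V'$ be the restriction of $V_2$ to the union of those components of $M_2$ that meet $M_1$. It is regular and stationary in $B_{2r}$. If $\Gamma'$ is such a component, then by \eqref{eq:agree} we may apply Proposition~\ref{prop:uc} to $V_1$ and $\Gamma'$. Thus $V_1=V'$ near every point of $\Gamma'$, and so $V_1\ge V'$ in $B_{2r}$. Equality holds in $B_{2r}\setminus\overline B_r$, where $V_1$ is carried by $M_1$.

So $V_1-V'$ is a stationary varifold in $B_{2r}$ with support in $\overline B_r$. It vanishes, by Lemma~\ref{lem:mp}(i) applied to a small enclosing sphere that touches the support. Since $V_1=V$ in $B_r$, we conclude that $V=V'$ in $B_r$. Hence $V$ is regular there.\qed

\appendix

\section{A constancy lemma and two maximum principles}

Here $F$ is an even elliptic integrand and $W$ is a stationary varifold, not necessarily rectifiable. Both lemmas are known, the second being due to Solomon--White \cite{SW}. We include the short proofs.

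For unit vectors $\nu,\xi$, ellipticity and evenness give $|D_pF(x,\nu)\cdot\xi|\le F(x,\xi)-c|\nu\wedge\xi|^2$, locally uniformly in $x$. Hence
\begin{equation}\label{eq:T}
T(\nu,\xi):=F(x,\nu)F(x,\xi)-(D_pF(x,\nu)\cdot\xi)(D_pF(x,\xi)\cdot\nu)\ge c|\nu\wedge\xi|^2 .
\end{equation}
If $D\psi\ne0$ and $Z=D_pF(x,D\psi)$, then for any function $f$ of one variable
\begin{equation}\label{eq:BZ}
\mathcal B(f(\psi)Z)=f'(\psi)\,T(\nu,D\psi)+f(\psi)\,\mathcal B(Z).
\end{equation}

\begin{lem}[constancy]\label{lem:const}
If $W$ is supported in the hyperplane $\{z=0\}$, then it is a locally constant multiple of that hyperplane.
\end{lem}

\begin{proof}
Let $e=\partial_z$. The fields $\phi\,z\,D_pF(x,e)$ give $\int\phi\,T(\nu,e)\,dW=0$. By \eqref{eq:T}, $\nu=\pm e$ almost everywhere. For horizontal fields $X$, stationarity then reads $\int\dv_y(F(x,e)X)\,d\|W\|=0$. So $\|W\|$ has zero distributional gradient on the hyperplane.
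\end{proof}

\begin{lem}[maximum principles]\label{lem:mp}
\hfill
\begin{enumerate}
\item[(i)] Suppose that, near $x_0$, $\spt\|W\|$ lies in a closed smooth domain whose boundary contains $x_0$ and has $H_F>0$ there for the outer normal. Then $x_0\notin\spt\|W\|$.
\item[(ii)] Suppose that $\{z=0\}$ has $H_F=0$ and $\spt\|W\|\subset\{z\ge0\}$. Then $\spt\|W\|\cap\{z=0\}$ is open in $\{z=0\}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Write the domain as $\{\psi_0\le0\}$ with $D\psi_0\neq0$, and let $\psi=\psi_0-|x-x_0|^4+\sigma$ with $\sigma>0$ small. Near $x_0$, the set $\spt\|W\|\cap\{\psi\ge0\}$ is compact, and $\psi\le\sigma$ on it. The level sets of $\psi$ have $H_F\ge c>0$ near $x_0$.

When $\nu$ is normal to a level set, \eqref{eq:first} shows that $\mathcal B(Z)=FH_F$. So in general $\mathcal B(Z)\ge c-C\gamma$, where $\gamma=|\nu\wedge(D\psi/|D\psi|)|$. Take $f(t)=e^{-1/t}$ for $t>0$ and $f(t)=0$ otherwise. By \eqref{eq:T} and \eqref{eq:BZ}, on $\spt\|W\|\cap\{\psi>0\}$,
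$$\mathcal B(f(\psi)Z)\ge f(\psi)\big(c\sigma^{-2}\gamma^2+c-C\gamma\big)>0$$
for small $\sigma$. By stationarity, $W$ vanishes in the neighbourhood $\{\psi>0\}$ of $x_0$.

(ii) If not, some closed disk $\{|y-y_0|\le s\}$ in $\{z=0\}$ meets the support at exactly one point $y_1$, lying on its boundary. Let
$$h(y)=e^{-a|y-y_0|^2}-e^{-as^2}.$$
For large $a$ the Jacobi operator of $\{z=0\}$ satisfies $Lh(y_1)>0$. As $h(y_1)=0$, there is a small closed disk $D_1$ centred at $y_1$ on which $Lh>|L1|\max_{D_1}|h|$.

Consider $\e h(y)-z$ on the part of the support lying in a short cylinder over $D_1$. For small $\e>0$ it is negative over $\partial D_1$. So its maximum $t\in[0,\e\max_{D_1}h]$ is attained over the interior of $D_1$. The graph of $\e h-t$ touches the support from below. For the downward normal its $F$-mean curvature is $L(\e h-t)+O(\e^2)>0$. This contradicts (i).
\end{proof}

\section{The Jacobi operator}\label{app:var}

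Under a variation with velocity $f\nu$ we have $\dot\nu=-\nabla f$, and the tangential part of $\dot A$ is $-\nabla^2f-fA^2$. Since $\Psi\nu=0$,
$$\dot H_F=-\tr(\Psi\nabla^2f)-\tr\big(D_p\Psi[\nabla f]A\big)-\sum_{i,l}F_{x_ip_ip_l}\nabla_lf-f\tr(\Psi A^2)+f\,R\cdot\nu .$$
By the symmetry of the third derivatives of $F$, the first three terms add up to $-\dv_M(\Psi\nabla f)$. Thus $\dot H_F=-Lf$, which with \eqref{eq:first} gives the formula for $Q$.

Now translate $M$ with constant velocity $a$. Neither $\nu$ nor $A$ changes, so $\dot H_F=R\cdot a$. If $H_F$ is constant, the tangential part of $a$ makes no contribution, so we also have $\dot H_F=-L(a\cdot\nu)$. This proves \eqref{eq:jacobi}.

\begin{thebibliography}{DDL}

\bibitem[All72]{All72} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. (2) \textbf{95} (1972), 417--491.

\bibitem[All74]{All74} W. K. Allard, \emph{A characterization of the area integrand}, Symposia Mathematica XIV, Academic Press, 1974, 429--444.

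\bibitem[All83]{All83} W. K. Allard, \emph{An a priori estimate for the oscillation of the normal to a hypersurface whose first and second variation with respect to an elliptic integrand is controlled}, Invent. Math. \textbf{73} (1983), 287--331.

\bibitem[Aro]{Aro} N. Aronszajn, \emph{A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order}, J. Math. Pures Appl. \textbf{36} (1957), 235--249.

\bibitem[Bel]{Bel} C. Bellettini, \emph{Extensions of Schoen--Simon--Yau and Schoen--Simon theorems via iteration \`a la De Giorgi}, Invent. Math. (2025).

\bibitem[BW]{BW} C. Bellettini and N. Wickramasekera, \emph{Stable CMC integral varifolds of codimension $1$: regularity and compactness}, arXiv:1802.00377.

\bibitem[DD]{DD} G. De Philippis and A. De Rosa, \emph{The anisotropic min-max theory: existence of anisotropic minimal and CMC surfaces}, Comm. Pure Appl. Math. \textbf{77} (2024).

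\bibitem[DDL]{DDL} G. De Philippis, A. De Rosa and Y. Li, \emph{Existence and regularity of min-max anisotropic minimal hypersurfaces}, arXiv:2409.15232.

\bibitem[DH]{DH} A. De Rosa and A. Halavati, \emph{The anisotropic Weyl law and Grassmannian equidistribution}, arXiv:2610.18599.

\bibitem[FT]{FT} B. Firester and R. Tsiamis, \emph{The anisotropic Michael--Simon inequality}, arXiv:2608.31164.

\bibitem[GT]{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem[HL]{HL} R. Harvey and H. B. Lawson, \emph{Extending minimal varieties}, Invent. Math. \textbf{28} (1975), 209--226.

\bibitem[MS]{MS} J. H. Michael and L. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$}, Comm. Pure Appl. Math. \textbf{26} (1973), 361--379.

\bibitem[Mor]{Mor} F. Morgan, \emph{The cone over the Clifford torus in $\R^4$ is $\Phi$-minimizing}, Math. Ann. \textbf{289} (1991), 341--354.

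\bibitem[Pit]{Pitts} J. T. Pitts, \emph{Existence and regularity of minimal surfaces on Riemannian manifolds}, Mathematical Notes 27, Princeton University Press, 1981.

\bibitem[SS]{SS} R. Schoen and L. Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. \textbf{34} (1981), 741--797.

\bibitem[SSA]{SSA} R. Schoen, L. Simon and F. J. Almgren, \emph{Regularity and singularity estimates on hypersurfaces minimizing parametric elliptic variational integrals}, Acta Math. \textbf{139} (1977), 217--265.

\bibitem[Sim]{Sim} L. Simon, \emph{Lectures on geometric measure theory}, Proc. Centre Math. Anal. Austral. Nat. Univ. 3, 1983.

\bibitem[SW]{SW} B. Solomon and B. White, \emph{A strong maximum principle for varifolds that are stationary with respect to even parametric elliptic functionals}, Indiana Univ. Math. J. \textbf{38} (1989), 683--691.

\bibitem[Wic]{Wic} N. Wickramasekera, \emph{A general regularity theory for stable codimension $1$ integral varifolds}, Ann. of Math. (2) \textbf{179} (2014), 843--1007.

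\end{thebibliography}

\end{document}
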